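\documentclass[letterpaper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\DeclareMathOperator{\ord}{ord}
\def\trop{\mathrm{trop}}

\newtheorem*{MT1}{The Main Theorem (First Statement)}
\newtheorem*{MT2}{The Main Theorem (Second Statement)}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}[Proposition]{Lemma}

\begin{document}

\title{The Octahedron Recurrence on Commuting Graphs:\\ Linear Recurrences and Quadratic Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Replacing the two spatial directions of the octahedron recurrence by two graphs with commuting adjacency matrices gives the $T$-system of a bipartite recurrent quiver. When both graphs are of finite Dynkin type, this system is known to be periodic. We determine what happens in all other cases. If one graph is affine and the other finite, every component of the solution obeys a linear recurrence with conserved coefficients. If both are affine, the degrees grow quadratically and there is a convex conserved quantity which keeps every positive orbit bounded up to monomial symmetries. Otherwise the degrees grow exponentially, at a rate which we compute. This proves the integrability conjecture and the entropy conjecture of Galashin and Pylyavskyy. The proofs do not use the classification of the graphs, and they cover the skew-symmetrizable case.
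\end{abstract}

\section{Historical Introduction}

Two lines of work meet in this paper. One is the combinatorics of the octahedron recurrence, where perfect matchings describe every term. The other is the theory of $T$-systems, which carries the recurrence into settings where no planar graph is available. We review both, and then describe two conjectures which lie between them.

\subsection{The Octahedron Recurrence}

The octahedron recurrence is
$$f(n+1,i,j)f(n-1,i,j)=f(n,i-1,j)f(n,i+1,j)+f(n,i,j-1)f(n,i,j+1).$$
It contains Dodgson condensation, the enumeration of Aztec diamond tilings, and the three term Gale-Robinson sequences. Speyer \cite{Sp} identified the Laurent monomials of $f(n,i,j)$ with the perfect matchings of a planar graph, and showed that each initial value occurs with exponent between $-1$ and $3$.

This formula controls the recurrence over long times. If the initial values are doubly periodic, the graph at time $n$ has $O(n^2)$ faces, so the degree is $O(n^2)$. That is the growth of a theta function along an arithmetic progression, which is where Somos's sequences came from. If instead $(i,j)$ ranges over a cylinder of finite height, the matchings lead to a linear recurrence in $n$ \cite{GP2}.

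\subsection{$T$-systems and Periodicity}

The two products in the recurrence run over the horizontal and the vertical neighbors of $(i,j)$. One may replace these by the neighbors of a vertex in two graphs $\Gamma$ and $\Delta$ on a common vertex set. When the adjacency matrices commute, the resulting $T$-system is a periodic sequence of cluster mutations.

Zamolodchikov's periodicity conjecture \cite{Zam}, in its extended form, concerns the product of two finite Dynkin diagrams. Fomin and Zelevinsky \cite{FZY} proved it when one factor is a point, Volkov \cite{Vol} when both are paths, and Keller \cite{Kel} in general; see also \cite{IIKKN}. Galashin and Pylyavskyy \cite{GP1} then showed that a $T$-system is periodic exactly when all components of both graphs are finite Dynkin diagrams. Chin \cite{Chin} extended this to the skew-symmetrizable case.

\subsection{Beyond Periodicity}

Galashin and Pylyavskyy classified the pairs in which one or both graphs are affine. They found $19$ items with one graph affine \cite{GP2}, and $40$ infinite families and $13$ exceptional pairs with both affine \cite{GP3}. They conjectured that all of these behave as the cylinder and the torus do.

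\begin{enumerate}
\item \emph{Integrability} \cite{Pyl,GP2}. If one graph is affine and the other finite, the values at each vertex obey a linear recurrence.
\item \emph{Entropy} \cite{GP3}. If each graph is finite or affine, the algebraic entropy is zero. If both are affine, the logarithms of the values grow quadratically.
\end{enumerate}

They proved that the hypotheses are necessary. Sufficiency was known in special families. The first conjecture holds for friezes, where $\Delta$ has no edges, by Assem, Reutenauer and Smith \cite{ARS} and Keller and Scherotzke \cite{KS}. It also holds for a path times a cycle \cite{Pyl,GP2}. Quadratic growth was proved in \cite{GP3} for tori, using Speyer's theorem, and for the pairs called twists. To our knowledge both conjectures were open in general. We prove them both.

\section{Introduction and Terminology}

\subsection{The Recurrence}

Let $V=V_0\sqcup V_1$ be a finite set. We read the subscript modulo $2$, so that $V_t$ is defined for every integer $t$. A \emph{commuting pair} is a pair of nonnegative integer $V\times V$ matrices $\Gamma$, $\Delta$ such that
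\begin{enumerate}
\item $\Gamma_{vw}=\Delta_{vw}=0$ when $v$ and $w$ lie in the same class, and $\Gamma_{vw}\Delta_{vw}=0$ always;
\item $D\Gamma$ and $D\Delta$ are symmetric for some positive diagonal matrix $D$;
\item $\Gamma\Delta=\Delta\Gamma$;
\item the graph of $\Gamma+\Delta$ is connected and has an edge.
\end{enumerate}
For $D=I$ these are the connected bipartite recurrent quivers of \cite{GP1}.

Products of vectors are taken entrywise, and $(A^\Gamma)_v=\prod_w A_w^{\Gamma_{vw}}$. The \emph{$T$-system} is the sequence of vectors $T(t)=(T_v(t))_{v\in V_t}$, $t\in\ZZ$, defined by
\begin{equation}\label{T}
T(t+1)\,T(t-1)=T(t)^\Gamma+T(t)^\Delta ,
\end{equation}
with $T_v(0)=x_v$ for $v\in V_0$ and $T_v(-1)=x_v$ for $v\in V_1$. Whenever we write $T_v(t)$, it is understood that $v\in V_t$. Let $\Phi$ be the automorphism of $\QQ(x)$ with $\Phi(T_v(t))=T_v(t+2)$. An element fixed by $\Phi$ is called \emph{conserved}.

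Each $T_v(t)$ is a cluster variable (see Section~\ref{coeff}). It is therefore a Laurent polynomial in the $x_w$ with nonnegative integer coefficients; this is the Laurent phenomenon together with the positivity theorem \cite{LS,GHKK}. Its \emph{degree} is the largest $\ell^1$ norm of an exponent vector. For $u\in\RR^V$, let $u^{\trop}_v(t)$ be the maximum of $e\cdot u$ over the monomials $x^e$ of $T_v(t)$. By positivity these numbers solve the \emph{tropical $T$-system}
\begin{equation}\label{trop}
u^{\trop}(t+1)+u^{\trop}(t-1)=\max\bigl(\Gamma u^{\trop}(t),\,\Delta u^{\trop}(t)\bigr).
\end{equation}
In additive formulas, a vector indexed by $V_t$ is extended by zero to $V$.

Let $\nu>0$ be the Perron eigenvector of $\Gamma+\Delta$. Its eigenspace is a line preserved by both matrices, so
$$\Gamma\nu=\gamma\nu,\qquad \Delta\nu=\delta\nu .$$
Every component of $\Gamma$ thus has spectral radius $\gamma$. The components of the Cartan matrix $2I-\Gamma$ are all of finite type if $\gamma<2$, and all affine if $\gamma=2$. The same goes for $\Delta$. Since \eqref{T} is symmetric in the two matrices, \emph{we assume from now on that $\gamma\ge\delta$}.

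\subsection{The Main Theorem}

\begin{MT1}
For every commuting pair and every $v\in V$, the following hold as $t\to\infty$.
\begin{enumerate}
\item If $\gamma<2$, then $T_v(t)$ is periodic.
\item If $\gamma=2>\delta$, then $\deg T_v(t)=\Theta(t)$.
\item If $\gamma=\delta=2$, then $\deg T_v(t)=\Theta(t^2)$.
\item If $\gamma>2$, then $(\deg T_v(t))^{1/t}\to\lambda$, where $\lambda>1$ and $\lambda+\lambda^{-1}=\gamma$.
\end{enumerate}
The sequence $T_v(t)$ obeys a linear recurrence over $\QQ(x)$ in cases 1 and 2, and in no other case.
\end{MT1}

Case 1 is the theorem of \cite{Kel,GP1,Chin}. We quote it to complete the list and do not use it. In the two middle cases we prove more.

\begin{MT2}
\leavevmode
\begin{enumerate}
\item[(A)] Suppose $\gamma=2>\delta$. For each $v$ there are conserved Laurent polynomials $H_0,\dots,H_{r-1}$ with integer coefficients such that
$$T_v(t+2r)+H_{r-1}T_v(t+2r-2)+\dots+H_0T_v(t)=0$$
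for all $t$ of the parity of $v$. They lie in the upper cluster algebra.
\item[(B)] Suppose $\gamma=\delta=2$. There is a convex function $G\colon\RR^V\to(0,\infty)$ such that, for all positive initial values $x=e^u$ and all $v$,
$$\lim_{t\to\infty}\frac{\log T_v(t)}{t^2}=\nu_v\,G(u).$$
It is constant along orbits and satisfies $G(u)\ge a\|(\Delta-\Gamma)u\|$ for some $a>0$. Consequently the ratios $T(t)^{\Delta}/T(t)^{\Gamma}$ stay bounded away from $0$ and $\infty$. For rational $u$, the sequence $(\Delta-\Gamma)u^{\trop}(t)$ is periodic.
\end{enumerate}
\end{MT2}

\subsection{Plan of the Paper}

Without matchings we cannot list the monomials of $T_v(t)$, but we can say where they lie. In Section~\ref{ends} we add coefficients to \eqref{T} and expand the solution twice, from its lowest monomial and from its highest. The first expansion is governed by the roots of $\Gamma$ and the second by the roots of $\Delta$. Section~\ref{examples} gives examples.

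In Section~\ref{linear} the first expansion shows that certain Hankel determinants vanish to high order, while the second bounds their degree. This forces them to be zero and proves (A). In Section~\ref{quadratic} we trap the exponents between two cones, which gives quadratic growth and then (B). Section~\ref{final} collects some further remarks.

\subsection{A Note on Sources}

The sign pattern in Section~\ref{ends} is the factorization of tropical $Y$-systems found in finite type by Nakanishi \cite{Nak} and used in \cite{IIKKN}. The passage from the lowest monomial to the highest is a form of \cite[Proposition 5.3]{FZ4}. Limits of $F$-polynomials along periodic mutation sequences were studied by Eager and Franco \cite{EF}, and Ishibashi and Kano \cite{IK} used eventually periodic signs to estimate entropy. Lemma~\ref{hankel} adapts the rationality argument of Borel and Dwork \cite{Dw}. The function $G$ imitates a canonical height, and Lemma~\ref{special} is a standard argument of nonlinear Perron--Frobenius theory \cite{GG}.

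\section{The Method of Two Ends}\label{ends}

Throughout this section $\gamma\ge2$. For a matrix $M$ we write $M_v$ for its row $v$, and $y^M$ for the vector with entries $y^{M_v}$.

\subsection{Chebyshev Matrices}

We call $u(t+1)+u(t-1)=\Gamma u(t)$ the \emph{free equation}. Let $U_k$, $k\in\ZZ$, be its matrix solution with $U_0=0$ and $U_1=I$. Then $U_{-k}=-U_k$, and every free solution is $U_{t+1}u(0)-U_tu(-1)$. If $v\in V_s$, then row $v$ of $U_k$ is supported on $V_{s+k-1}$. Define $U'_k$ in the same way from $\Delta$, and put
$$c(t)=U_{t+1}+U_t,\qquad c'(t)=U'_{t+1}+U'_t .$$
All of these matrices are polynomials in $\Gamma$ and $\Delta$, so they commute. We have $c(0)=c'(0)=I$ and $c(-1)=c'(-1)=-I$.

\begin{Lemma}\label{signs}
For $k\ge1$, the matrix $U_k$ is nonnegative and has no zero row. The same holds for $U'_k$ if $\delta\ge2$. If $\delta<2$, there is an integer $h\ge2$ such that this holds for $1\le k<h$, and $U'_h=0$.
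\end{Lemma}

\begin{proof}
We argue for $\Delta$, with any value of $\delta$; the argument applies equally to $\Gamma$. The simple reflections of the root system with Cartan matrix $2I-\Delta$ act on row vectors. The reflection at $w$ replaces $r_w$ by $(r\Delta)_w-r_w$. Rows $v$ of $U'_k$ and of $U'_{k-1}$ are supported on opposite classes. Reflecting at all vertices of the second class therefore turns row $v$ of $U'_k+U'_{k-1}$ into row $v$ of $U'_k+U'_{k+1}$. By induction, every row of $U'_{k+1}+U'_k$ is a real root, so its entries are all $\ge0$ or all $\le0$ \cite[Chapters 1 and 3]{Kac}.

Write $U'_k\nu=[k]\nu$ with $[k]$ a scalar. If $U'_k\ge0$ and $[k]>0$, then each row of $U'_k$ has a positive entry, and the last paragraph gives $U'_{k+1}\ge0$. If $\delta\ge2$, then $[k]>0$ for all $k\ge1$ and we are done. If $\delta<2$, let $h$ be the least $k\ge1$ with $[k]\le0$. Then $U'_h\ge0$ and $U'_h\nu\le0$, so $U'_h=0$.
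\end{proof}

When $\delta\ge2$ we put $h=\infty$.

\begin{Lemma}\label{affine}
Suppose $\gamma=2$.
\begin{enumerate}
\item There is an even $P>0$ such that, for every free solution $u$, the difference $u(t+P)-u(t)$ depends only on the parity of $t$.
\item The matrix $c(t+P)-c(t)$ is nonnegative and has no zero row.
\item The matrices $c(t)(\Gamma-2I)$ are bounded.
\end{enumerate}
\end{Lemma}

\begin{proof}
The matrix $\Gamma$ is diagonalizable, and its eigenvalues lie in $[-2,2]$. By Kronecker's theorem each is $2\cos\theta$ with $\theta\in[0,\pi]$ a rational multiple of $\pi$. The corresponding eigenvalue of $U_k$ is $\sin k\theta/\sin\theta$, which means $(\pm1)^{k+1}k$ at the eigenvalues $\pm2$. Choose $P$ even with every $P\theta\in2\pi\ZZ$. Then $U_{k+P}-U_k$ depends only on the parity of $k$, which gives the first claim.

Next, $c(t+sP)$ is linear in $s$ and nonnegative for large $s$, so its increment is nonnegative. The increment has no zero row because $c(t)\nu=(2t+1)\nu$. Finally, the eigenvalue of $c(t)$ is $\sin((2t+1)\theta/2)/\sin(\theta/2)$, which is bounded unless $\theta=0$. This gives the third claim.
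\end{proof}

\subsection{The Lower End}\label{coeff}

Take new variables $y_v$, $v\in V$. Define $F(t)=(F_v(t))_{v\in V_t}$ by $F(-1)=F(0)=1$ and
\begin{equation}\label{F}
F(t+1)\,F(t-1)=F(t)^\Gamma+y^{c(t)}F(t)^\Delta\qquad(t\ge0).
\end{equation}
Only the rows $c_v(t)$ with $v\in V_{t+1}$ occur here. Let $J$ be the diagonal matrix with entries $+1$ on $V_1$ and $-1$ on $V_0$.

\begin{Proposition}\label{lower}
Each $F_v(t)$ lies in $\ZZ[y]$ and has constant term $1$. Each of its exponent vectors is a sum of vectors $c_w(s)$ with $s\ge0$ and $w\in V_{s+1}$. Moreover,
\begin{equation}\label{sep}
T_v(t)=x^{g_v(t)}F_v(t)(\hat y),\qquad\text{where } g(t)=U_{t+1}-U_t,\quad \hat y=x^{J(\Delta-\Gamma)} .
\end{equation}
\end{Proposition}

\begin{proof}
Put $b_{wv}=J_{vv}(\Delta-\Gamma)_{vw}$. This is a skew-symmetrizable exchange matrix $B$. Mutate it at all vertices of $V_1$; these mutations commute. The entries between the two classes change sign. The entry for $w,w'\in V_0$ becomes $(\Gamma\Delta-\Delta\Gamma)_{w'w}=0$. So $B$ becomes $-B$, and mutating at all of $V_0$ restores $B$. The exchange relations along this sequence are \eqref{T}.

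Now use principal coefficients. Suppose that the $c$-vectors at the class being mutated are nonnegative. The mutation rule then negates them, and adds $\sum_v\Gamma_{wv}c_v$ to the $c$-vector at each $w$ in the other class. By Lemma~\ref{signs} and induction, the $c$-vector mutated at $v$ at time $t$ is $c_v(t)$. Hence \eqref{F} is the recursion for the $F$-polynomials, and these lie in $\ZZ[y]$ \cite[Propositions 3.6 and 5.1]{FZ4}.

The vectors $c_w(s)$ are nonnegative and nonzero. Power series with constant term $1$, supported on the monoid they generate, form a group under multiplication. By \eqref{F}, every $F_v(t)$ lies in this group.

For \eqref{sep}, note that $g$ is a free solution with $g(-1)=g(0)=I$. For $v\in V_{t+1}$, row $v$ of $c(t)J$ equals row $v$ of $g(t)$. So $\hat y^{c(t)}=x^{(\Delta-\Gamma)g(t)}$ on $V_{t+1}$. Multiplying \eqref{F} by $x^{\Gamma g(t)}$ shows that the right side of \eqref{sep} solves \eqref{T}, and it has the correct initial values.
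\end{proof}

\subsection{The Upper End}

Define matrices $f(t)$ by $f(-1)=f(0)=0$ and
\begin{equation}\label{f}
f(t+1)+f(t-1)=\begin{cases}\Delta f(t)+c(t)& 0\le t<h,\\ \Gamma f(t)& t\ge h.\end{cases}
\end{equation}

\begin{Proposition}\label{upper}
The vector $f_v(t)$ is an exponent of $F_v(t)$, and every exponent $e$ of $F_v(t)$ satisfies $e\le f_v(t)$. If $\delta\ge2$, then $f_v(t)-e$ is a sum of vectors $c'_w(s)$ with $s\ge0$ and $w\in V_{s+1}$, and
\begin{equation}\label{cc}
(\Delta-\Gamma)f(t)=c'(t)-c(t).
\end{equation}
\end{Proposition}

\begin{proof}
Put $\tilde F(t)=y^{-f(t)}F(t)$ and $k(t)=c(t)+(\Delta-\Gamma)f(t)$. Equation \eqref{F} becomes
$$\tilde F(t+1)\,\tilde F(t-1)=\begin{cases}\tilde F(t)^\Delta+y^{-k(t)}\tilde F(t)^\Gamma&0\le t<h,\\ \tilde F(t)^\Gamma+y^{k(t)}\tilde F(t)^\Delta&t\ge h.\end{cases}$$
For $0\le t<h$, since the matrices commute,
$$k(t+1)+k(t-1)=\Gamma c(t)+(\Delta-\Gamma)\bigl(\Delta f(t)+c(t)\bigr)=\Delta k(t).$$
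The initial values are those of $c'$, so $k(t)=c'(t)$ for $t\le h$. This gives \eqref{cc} when $h=\infty$.

If $h$ is finite, then $k(h-1)=U'_{h-1}$ and $k(h)=-U'_{h-1}$. For $t\ge h$ we have $k(t+1)+k(t-1)=\Gamma k(t)$. Therefore $k(h+s)=-c(s)U'_{h-1}$ for $s\ge0$.

By Lemma~\ref{signs}, every monomial coefficient in the recursion for $\tilde F$ has a nonzero exponent vector with entries $\le0$. So $\tilde F_v(t)$ is a power series in the $y_w^{-1}$ with constant term $1$, supported on the monoid generated by those exponents. It is also a Laurent polynomial, and the claims follow.
\end{proof}

\subsection{First Consequences}

\begin{Proposition}\label{easy}
If $\gamma=2>\delta$, then $\deg F_v(t)=O(t)$ and $\deg T_v(t)=\Theta(t)$. If $\gamma>2$, then $(\deg T_v(t))^{1/t}\to\lambda$.
\end{Proposition}

\begin{proof}
By Proposition~\ref{upper} and \eqref{sep}, both degrees are $O(\|f(t)\|+\|g(t)\|)$. If $\delta<2$, then $f$ eventually solves the free equation. So $f$ and $g$ are $O(t)$ when $\gamma=2$, and $O(\lambda^t)$ when $\gamma>2$. If $\gamma>2$ and $\delta\ge2$, then $f(t)=\sum_{0\le s<t}U'_{t-s}c(s)=O(t^2\lambda^t)$, because $\delta\le\gamma$.

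For the lower bounds, write $U_k\nu=[k]\nu$. Since $\gamma\ge\delta$, the restriction of $[t+1]\nu$ to $V_t$ solves \eqref{trop} for $t\ge0$. Hence $\deg T_v(t)\ge[t+1]\nu_v/\max_w\nu_w$. Here $[t+1]=t+1$ if $\gamma=2$, and $[t+1]\ge\lambda^t$ if $\gamma>2$.
\end{proof}

\section{Examples}\label{examples}

\subsection{The Kronecker Frieze}

Let $V_0=\{0\}$ and $V_1=\{1\}$, join the two vertices by a double edge of $\Gamma$, and let $\Delta=0$. Then $h=2$. The first polynomials are $1+y_1$ and $(1+y_1)^2+y_0y_1^2$. Dropping the vertex from the notation, one has the familiar relation
$$F(t+1)=(1+y_1+y_0y_1)F(t)-y_0y_1F(t-1).$$
Its characteristic roots are power series, vanishing at $y=0$ to orders $0$ and $2$. In general we will first find infinitely many roots of increasing order, and then show that finitely many suffice.

\subsection{Products}

For connected bipartite graphs with adjacency matrices $A$ and $A'$, take $\Gamma=A\otimes I$ and $\Delta=I\otimes A'$. Paths and even cycles give the octahedron recurrence on a rectangle, a cylinder or a torus. The Main Theorem applies equally to $\hat E_8\times E_8$, where it gives linear recurrences for a system in $72$ variables. For $\hat E_8\times\hat E_8$ it gives quadratic growth in $81$ variables.

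\subsection{The Smallest Torus}

Take the product of two double edges. Then $V_1=\{a,a'\}$ and $V_0=\{b,b'\}$, with $b$ joined to $a$ in $\Gamma$ and to $a'$ in $\Delta$. We find
$$F_b(2)=(1+y_a)^2+y_by_a^2(1+y_{a'})^2 .$$
This counts the $8$ matchings of the Aztec diamond of order $2$. The total exponent on $V_1$ minus the total exponent on $V_0$ runs from $0$ to $3$. It is half the number of dimers pointing in one of the two directions. This statistic survives for every affine pair, and it is the key to Section~\ref{quadratic}.

\section{Proof I: Linear Recurrences}\label{linear}

In this section $\gamma=2>\delta$. We work in $\mathcal R=\QQ[[y]]$, and $\ord$ denotes the order of vanishing at $y=0$.

\subsection{A Rationality Criterion}

\begin{Lemma}\label{hankel}
Let $A_0,A_1,\dots\in\ZZ[y]$ satisfy $\deg A_s\le C(s+1)$. Suppose that
$$A_s=\sum_{m}C_m\lambda_m^{\,s}\qquad(s\ge0),$$
where $m$ runs over a countable set, $C_m,\lambda_m\in\mathcal R$, and both $\ord C_m$ and $\ord\lambda_m$ tend to infinity. Then $\sum_sA_sz^s$ is a rational function of $z$ over $\QQ(y)$.
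\end{Lemma}

\begin{proof}
Let $W_N=\det(A_{i+j})_{0\le i,j<N}$. This is a polynomial of degree at most $CN^2$.

Fix $M>2C$. Let $p(z)=\sum_kp_kz^k$ be the product of the factors $z-\lambda_m$ with $\ord\lambda_m<M$, and let $r$ be its degree. For each $i\ge r$, replace row $i$ of the matrix by the combination $\sum_kp_k\cdot(\text{row }i-r+k)$ of the original rows. This is a unitriangular operation over $\mathcal R$. The new entries are
$$\sum_m C_m\,p(\lambda_m)\,\lambda_m^{\,i-r+j},$$
and they have order at least $M(i-r)$. Therefore
$$\ord W_N\ge \tfrac12M(N-r)(N-r-1).$$
For large $N$ this exceeds the bound on the degree, so $W_N=0$. By Kronecker's criterion, a power series over a field is rational if all its sufficiently large Hankel determinants vanish \cite[Chapter I]{Sal}.
\end{proof}

We also need Fatou's lemma. Let $R$ be a unique factorization domain, and suppose that a series in $R[[z]]$ is rational over the fraction field. If it equals $p/q$ in lowest terms with $q(0)=1$, then $p,q\in R[z]$. Indeed, for each prime of $R$ the series converges in the open unit disc of the associated absolute value. The reciprocal roots of $q$ therefore have absolute value at most $1$.

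\subsection{The Expansion at Large Times}

\begin{Proposition}\label{expansion}
Fix $t\ge0$ and $v\in V_t$. There are series $\Lambda_*\in\mathcal R$ and $\Lambda_w\in\mathcal R$, $w\in V$, with $\ord\Lambda_w\ge1$, such that
$$F_v(t+sP)=\sum_{m\in\ZZ_{\ge0}^V}C_m\Bigl(\Lambda_*\prod_w\Lambda_w^{m_w}\Bigr)^{s}\qquad(s\ge0),$$
where $C_m\in\mathcal R$ and $\ord C_m\ge\sum_wm_w$.
\end{Proposition}

\begin{proof}
Put $\phi(t)=\log F(t)$. Equation \eqref{F} reads
$$\phi(t+1)+\phi(t-1)=\Gamma\phi(t)+j(t),\qquad j(t)=\log\bigl(1+y^{c(t)}e^{(\Delta-\Gamma)\phi(t)}\bigr),$$
with $j(t)$ supported on $V_{t+1}$. Its solution is $\phi(t)=\sum_{0\le s<t}U_{t-s}\,j(s)$. By Lemma~\ref{affine}, $\ord j(s)\to\infty$. So
$$\phi^\infty(t)=\sum_{s\ge0}U_{t-s}\,j(s)$$
converges in $\mathcal R^V$. It is a free solution, supported on $V_t$ at time $t$. For $w\in V_{t+1}$ define
$$Z_w(t)=y^{c_w(t)}\exp\bigl((\Delta-\Gamma)\phi^\infty(t)\bigr)_w .$$
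Since $U_{-k}=-U_k$, the difference $\psi=\phi-\phi^\infty$ satisfies
\begin{equation}\label{psi}
\psi(t)=\sum_{k\ge1}U_k\log\bigl(1+Z(t+k)\,e^{(\Delta-\Gamma)\psi(t+k)}\bigr)\qquad(t\ge0).
\end{equation}

Regard \eqref{psi} as an equation for the whole family $(\psi(t))_{t\ge0}$ of vectors of series without constant term. Each $Z_w(t)$ has positive order. So if two families agree to order $N$, the resulting right sides agree to order $N+1$. Hence $\psi$ is the limit of the iteration started at $0$.

Run the same iteration with the $Z_w(t)$ treated as independent indeterminates. Each monomial receives finitely many contributions, and each round fixes one more total degree. The equation is invariant under shifting $t$ by $2$. It follows that
\begin{equation}\label{universal}
e^{\psi_v(t)}=\sum_n\kappa_n\prod_{k\ge1}\ \prod_{w\in V_{t+k+1}}Z_w(t+k)^{n_{w,k}},
\end{equation}
where $n$ runs over finitely supported arrays of nonnegative integers. The rational numbers $\kappa_n$ depend on $v$ but not on $t$. The sum converges in $\mathcal R$, because $\ord Z_w(t+k)$ is positive and tends to infinity with $k$.

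Now $c$ and $\phi^\infty$ are free solutions. So is $(\Delta-\Gamma)\phi^\infty$, since the matrices commute. Lemma~\ref{affine} gives
$$Z_w(t+P)=\Lambda_wZ_w(t),\qquad e^{\phi^\infty_v(t+P)}=\Lambda_*e^{\phi^\infty_v(t)},$$
with $\Lambda_w$ and $\Lambda_*$ independent of $t$, and with $\ord\Lambda_w\ge1$. Apply \eqref{universal} at time $t+sP$, multiply by $e^{\phi_v^\infty(t+sP)}$, and collect terms according to $m_w=\sum_kn_{w,k}$.
\end{proof}

\subsection{Proof of (A)}

By Propositions~\ref{easy} and~\ref{expansion}, Lemma~\ref{hankel} applies to $A_s=F_v(t+sP)$. By Fatou's lemma, $\sum_sA_sz^s=p/q$ with $p,q\in\ZZ[y][z]$ and $q(0)=1$. We may therefore substitute $y=\hat y$. The vector $g_v(t+sP)$ is linear in $s$, so \eqref{sep} shows that $\sum_sT_v(t+sP)z^s$ is rational over $\QQ(x)$.

Put $a_s=\Phi^s(x_v)$. Combining the residue classes of $t$ modulo $P$, we see that $\sum_{s\ge0}a_sz^s$ is rational. Take the relation
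$$a_{s+r}+H_{r-1}a_{s+r-1}+\dots+H_0a_s=0$$
of least order which holds for all large $s$. Its coefficients are those of the reduced denominator. Every $a_s$ is a Laurent polynomial in every cluster, so by Fatou's lemma the same is true of the $H_k$. That is, they lie in the upper cluster algebra.

Applying $\Phi$ gives a second monic relation of order $r$ for large $s$, with coefficients $\Phi(H_k)$. By minimality $\Phi(H_k)=H_k$. Applying negative powers of $\Phi$ now shows that the relation holds for all $s\in\ZZ$. \qed

\section{Proof II: Quadratic Growth}\label{quadratic}

In this section $\gamma=\delta=2$. Constants depend only on the pair $(\Gamma,\Delta)$ unless initial values are being discussed.

\subsection{Two Cones}

The entries of $f(t)$ grow like $t^3$, so Proposition~\ref{upper} alone is not enough. We show that the cubic part of every exponent disappears under the substitution $y=\hat y$.

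\begin{Proposition}\label{cones}
We have $\deg T_v(t)=O(t^2)$.
\end{Proposition}

\begin{proof}
For a row vector $e$, put
$$\partial(e)=eJ\nu=\sum_{w\in V_1}\nu_we_w-\sum_{w\in V_0}\nu_we_w .$$
Since $J$ anticommutes with $\Gamma$ and $\Delta$, the vector $J\nu$ has eigenvalue $-2$ for both. On this vector $c(s)$ and $c'(s)$ both act by $(-1)^s$. By \eqref{f}, $f(t)$ acts on it by $(-1)^{t+1}t(t+1)/2$. So for $w\in V_{s+1}$ and $v\in V_t$,
\begin{equation}\label{defect}
\partial(c_w(s))=\partial(c'_w(s))=\nu_w,\qquad \partial(f_v(t))=\nu_v\,\frac{t(t+1)}2 .
\end{equation}

Let $e$ be an exponent of $F_v(t)$, and abbreviate $f_v(t)$ to $f$. By Proposition~\ref{lower}, $e$ is a sum of some number $N$ of vectors $c_w(s)$. By Proposition~\ref{upper}, $f-e$ is a sum of some number $N'$ of vectors $c'_w(s)$. Applying $\partial$ to $e+(f-e)=f$ and using \eqref{defect}, we get
$$N+N'=O(t^2).$$
The third part of Lemma~\ref{affine}, applied to $\Gamma$ and to $\Delta$, now gives
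$$e(\Gamma-2I)=O(t^2),\qquad (f-e)(\Delta-2I)=O(t^2).$$
The first estimate also applies to $f$, which is itself an exponent. By \eqref{cc} and commutativity, $f(\Delta-\Gamma)=O(t)$. Hence
$$e(\Delta-\Gamma)=f(\Delta-\Gamma)+f(\Gamma-2I)-(f-e)(\Delta-2I)-e(\Gamma-2I)=O(t^2).$$
By \eqref{sep}, each exponent of $T_v(t)$ has the form
$$g_v(t)+eJ(\Delta-\Gamma)=g_v(t)-e(\Delta-\Gamma)J .$$
Since $g(t)=O(t)$, this is $O(t^2)$.
\end{proof}

\subsection{One Explicit Orbit}

Let $\nu^*$ be the positive left eigenvector $D\nu$ of $\Gamma$ and $\Delta$. We have $\nu^*\cdot J\nu=0$, so we may rescale $\nu^*$ to make $\sum_{v\in V_t}\nu^*_v\nu_v=1$ for both classes.

\begin{Lemma}\label{special}
There are $\ell\in\RR^V$ and $\kappa\in\RR$ such that $T_v(t)=\exp(\ell_v+\kappa\nu_vt^2)$ solves \eqref{T}.
\end{Lemma}

\begin{proof}
Put $\Psi(\ell)=\frac12\log(e^{\Gamma\ell}+e^{\Delta\ell})$. We need $\Psi(\ell)=\ell+\kappa\nu$. The map $\Psi$ is continuous, monotone and convex, and it commutes with adding multiples of $\nu$. For large $K$, the set $S=\{\ell:\Psi(\ell)\le\ell+K\nu\}$ is nonempty, closed, convex and mapped into itself by $\Psi$.

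Since $\Psi(\ell)\ge\frac14(\Gamma+\Delta)\ell$, the vector $r=\ell-\frac14(\Gamma+\Delta)\ell$ satisfies $r\ge-K\nu$ on $S$. Also $\nu^*\cdot r=0$, so $r$ is bounded on $S$. The kernel of $I-\frac14(\Gamma+\Delta)$ is $\RR\nu$. Hence $S/\RR\nu$ is compact, and Brouwer's theorem gives a fixed point in it.
\end{proof}

\subsection{The Conserved Quantity}

We treat positive solutions and tropical solutions together. Given $u\in\RR^V$, let $u(t)$ stand either for $\log T(t)$ at $x=e^u$, or for $u^{\trop}(t)$. Put $\eta(t)=(\Delta-\Gamma)u(t)$, which is supported on $V_{t+1}$. Note that $\eta(-1)+\eta(0)=(\Delta-\Gamma)u$. In both cases
\begin{align}
u(t+1)+u(t-1)&=\Gamma u(t)+\theta(\eta(t)),\label{u}\\
\eta(t+1)+\eta(t-1)&=\Gamma\eta(t)+(\Delta-\Gamma)\,\theta(\eta(t)).\label{eta}
\end{align}
Here $\theta(z)$ is $\log(1+e^z)$ in the first case and $\max(0,z)$ in the second, and it is applied to the coordinates in $V_{t+1}$. Put $m(t)=\nu^*\cdot u(t)$. Since $\nu^*\cdot\eta(t)=0$,
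\begin{equation}\label{m}
m(t+1)-2m(t)+m(t-1)=\sum_{v\in V_{t+1}}\nu^*_v\Bigl(\theta(\eta_v(t))-\tfrac12\eta_v(t)\Bigr).
\end{equation}
The bracket is at least $\log2$ in the first case, and equals $\frac12|\eta_v(t)|$ in the second.

Define $G(u)$ and $G^{\trop}(u)$ to be $\limsup_{t\to\infty}m(t)/t^2$ in the two cases. They have the following properties.
\begin{enumerate}
\item By positivity of the coefficients and Proposition~\ref{cones}, the functions $u\mapsto m(t)/t^2$, $t\ge1$, are convex and have a common Lipschitz constant. They are bounded at one point: the point given by Lemma~\ref{special} in the first case, and $u=0$ in the second. So $G$ and $G^{\trop}$ are finite, convex and Lipschitz.
\item Both are unchanged when the initial data are moved two steps along the orbit.
\item By \eqref{m}, $G>0$ and $G^{\trop}\ge0$. Since the coefficients of $T_v(t)$ are positive integers, $G\ge G^{\trop}$. The function $G^{\trop}$ is positively homogeneous.
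\item Both depend only on $(\Delta-\Gamma)u$. Indeed, a free solution starting in $\ker(\Delta-\Gamma)$ stays there. Adding it to a solution of \eqref{u} gives another solution, and changes $m(t)$ by $O(t)$.
\end{enumerate}

\begin{Lemma}\label{proper}
There is $a>0$ with $G^{\trop}(u)\ge a\|(\Delta-\Gamma)u\|$ for all $u\in\RR^V$.
\end{Lemma}

\begin{proof}
First let $u$ be an integer vector outside $\ker(\Delta-\Gamma)$. The recurrence \eqref{eta} can be run backwards, and $0$ solves it in the tropical case. So the integer vectors $\eta(t)$ never vanish at two consecutive times. By \eqref{m}, $G^{\trop}(u)\ge a_0$, where $a_0=\frac18\min_v\nu^*_v$.

Now let $u$ be real with $G^{\trop}(u)=0$, and let $\epsilon>0$. By Dirichlet's theorem there are an integer $N\ge1$ and $u'\in\ZZ^V$ with $\|Nu-u'\|<\epsilon$. Then $G^{\trop}(u')=O(\epsilon)$. For small $\epsilon$ this forces $(\Delta-\Gamma)u'=0$, and so $(\Delta-\Gamma)u=O(\epsilon)$. Letting $\epsilon\to0$, we find that $G^{\trop}$ vanishes only on $\ker(\Delta-\Gamma)$. The lemma follows from continuity and homogeneity on the quotient by this kernel.
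\end{proof}

\subsection{Proof of (B)}

By Lemma~\ref{proper} and properties 2 and 3, the sequence $\eta(t)$, $t\in\ZZ$, is bounded in both cases. In the first case this says that $T(t)^\Delta/T(t)^\Gamma$ stays bounded away from $0$ and $\infty$. In the tropical case with $u$ rational, the $\eta(t)$ have a common denominator and so take finitely many values. Since \eqref{eta} is reversible, they are periodic.

Next we show that, in both cases,
\begin{equation}\label{shape}
u_v(t)=\nu_v\,m(t)+O(t)\qquad(v\in V_t).
\end{equation}
Decompose $u(t)$ into joint eigenspaces of $\Gamma$ and $\Delta$. Where the two eigenvalues differ, the component is bounded, because $\eta(t)$ is. Where they agree and lie in $(-2,2)$, the matrices $U_k$ are bounded. The source term in \eqref{u} is bounded too, so this component is $O(t)$. The remaining eigenspaces are the lines through $\nu$ and $J\nu$, since $\Gamma+\Delta$ is connected. As $u(t)$ is supported on $V_t$, it is within $O(t)$ of a multiple of the restriction of $\nu$ to $V_t$. Pairing with $\nu^*$ identifies the multiple and gives \eqref{shape}.

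It remains to see that $m(t)/t^2$ converges in the first case. The state $\eta(-1)+\eta(0)$ lies in the image of $\Delta-\Gamma$. This space is the direct sum of its parts supported on $V_0$ and on $V_1$. Each step of \eqref{eta} negates one part and adds a function of the other, so it preserves Lebesgue measure. The sets $\{G\le K\}$ are compact and invariant under two steps, and they exhaust the space.

By Birkhoff's ergodic theorem, the time averages of the right side of \eqref{m} converge for almost every state. So $m(t)/t^2$ converges for a dense set of $u$. By the common Lipschitz bound it converges for every $u$, necessarily to $G(u)$. Together with \eqref{shape}, this proves (B). \qed

\subsection{Proof of the First Statement}

Cases 2 and 4 are Proposition~\ref{easy}, and the upper bound in case 3 is Proposition~\ref{cones}. For the lower bound, choose $u\notin\ker(\Delta-\Gamma)$. By Lemma~\ref{proper}, the tropical $m(t)$ has $\limsup m(t)/t^2>0$. If $u$ is chosen integral, the right side of \eqref{m} is periodic, so $m(t)/t^2$ converges. By \eqref{shape}, $u^{\trop}_v(t)$ grows quadratically for every $v$, and hence so does $\deg T_v(t)$.

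Linear recurrences hold in case 1 by periodicity and in case 2 by (A). Conversely, suppose that $T_v(t)$ obeys a linear recurrence. By Fatou's lemma it eventually obeys a monic one with Laurent polynomial coefficients, so its degree is $O(t)$. This excludes cases 3 and 4. \qed

\section{Some Final Observations}\label{final}

\subsection{Loops and Common Edges}

The first condition on a commuting pair is mostly a convenience. Let $\Gamma$ and $\Delta$ satisfy only the other three, and run \eqref{T} at all vertices at all times. On $V\times(\ZZ/2)^2$, let $\Gamma$ also flip the first extra coordinate, and let $\Delta$ flip the second. Each connected component is then a commuting pair with the same $\gamma$ and $\delta$, and the original system is a specialization of the new one.

The Laurent property, the upper bounds on degrees, and the existence of monic linear recurrences all survive specialization. For example, take $\Gamma=2I$ and let $\Delta$ be a finite Dynkin diagram. We get linear recurrences for the $Q$-system
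$$Q_v(t+1)Q_v(t-1)=Q_v(t)^2+\prod_wQ_w(t)^{\Delta_{vw}}$$
with arbitrary nonzero initial values.

\subsection{Soliton Resolution}

For a path times a cycle, Galashin and Pylyavskyy \cite{GP2} showed that the tropical system eventually splits into independent systems, one on each affine component. For rational initial values this holds for every pair with $\gamma=2>\delta$.

Indeed, by \eqref{u} the second difference of $\nu^*\cdot u^{\trop}(t)$ is $\sum_v\nu^*_v\max(0,\eta_v(t))$. This is nonnegative, and its nonzero values are bounded below. Since $u^{\trop}(t)=O(t)$, it must vanish for large $t$. From then on the maximum in \eqref{trop} is always attained by $\Gamma$, and the components of $\Gamma$ evolve independently by the free equation. Reversing time gives the same conclusion as $t\to-\infty$.

\subsection{What Is Not Proved Here}

We have not determined the minimal order of the recurrences in (A). In (B), the conserved quantity $G$ is a convex function, and we do not claim that it is algebraic. On a torus the dimer model supplies algebraic conserved quantities \cite{GK}, and for the Toda reductions the solutions are written in theta functions in \cite{BGM}. Quadratic growth and bounded orbits suggest that every pair of affine graphs has a solution in theta functions. Our arguments do not show this.

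\end{document}
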